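\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Square Ice at a Reflecting Wall and the Anti-Symmetric Gaussian Ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the anti-symmetric GUE--corners process is the universal limit of square ice at a
point where a reflecting wall meets a straight side of the domain. In particular, it describes the
first rows of a uniformly random vertically symmetric alternating sign matrix. For the six--vertex
model with $c\ge\max(a,b)$ we find a necessary and sufficient condition for this limit.
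\end{abstract}

\section{Introduction}

An alternating sign matrix (ASM) is a square matrix of $0$s, $1$s and $-1$s in which the nonzero
entries of every row and every column read $1,-1,1,\dots,-1,1$. It is \emph{vertically symmetric}
(a VSASM) if it is unchanged by reversing the order of the columns. The size $N=2n+1$ is then odd,
and the central column is $1,-1,1,\dots,1$. VSASMs were counted by Kuperberg \cite{K}.

Gorin \cite{G}, building on \cite{GP}, proved that the first rows of a uniformly random ASM converge
to the GUE--corners process. The nonzero entries of these rows gather around the central column.
In a VSASM this column is frozen and acts as a wall, so a different limit is to be expected.

Let $G$ be an infinite real anti-symmetric matrix with independent $N(0,1)$ entries above the
diagonal. The nonzero eigenvalues of its top--left $k\times k$ corner are $\pm\sqrt{-1}\,g^k_i$, where
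$g^k_1>\dots>g^k_{\lfloor k/2\rfloor}>0$. The array $g=(g^k_i)$ is the \emph{anti-symmetric
GUE--corners process} of \cite{FN}, \cite{D}. Convergence of arrays will always mean convergence of
finite-dimensional distributions.

\begin{theorem}\label{th_VSASM}
Take a uniformly random VSASM of size $N$, and let $N\to\infty$ through odd values.
\begin{enumerate}
\item For each fixed $k$, with probability tending to $1$, row $k$ has $k$ entries equal to $1$.
\item Let $\eta^k_i$, $1\le i\le\lfloor k/2\rfloor$, be the distance from the central column to the
$i$th rightmost $1$ of row $k$ (or $0$, if there is no such entry). Then
$\sqrt{8/(3N)}\,\eta^k_i$ converges to $g$.
\end{enumerate}
\end{theorem}

Our main goal is to show that this limit does not depend on the shape of the domain.
A configuration of the six--vertex model on a finite set $\Omega\subset\Z^2$ declares each edge
occupied or empty. At every vertex of $\Omega$, the number of occupied edges on the left and below must equal
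the number on the right and above. Thus occupied edges form up--right paths. A boundary condition fixes the
states of some edges, including all those with an endpoint outside $\Omega$. A configuration has probability
proportional to
\begin{equation}\label{eq_weight}
u^{\#\{\text{vertices with four occupied edges}\}}\;
v^{\#\{\text{vertices with just the two vertical edges occupied}\}}.
\end{equation}
We assume that some configuration has positive weight. Throughout, $0\le u\le1$ and $0<v\le 1$ are fixed.
The usual weights $(a,b,c)$ correspond to $u=a^2/c^2$, $v=b^2/c^2$, see \cite[Lemma 2.1]{GN}.
Square ice is $u=v=1$, and $u=0$, $v=1$ gives non-intersecting paths, i.e.\ lozenge tilings.We say that the domain \emph{has a wall} if it contains a rectangle
$R=\{1,\dots,L\}\times\{1,\dots,N\}$ with the following boundary condition:
\begin{itemize}
\item no edge with both endpoints in $R$ is fixed;
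\item the edges leaving $R$ through its bottom and right sides are fixed to be empty;
\item the edges entering $R$ from the left are fixed to be occupied in even rows and empty in odd rows.
\end{itemize}
The rest of the domain is arbitrary, and it may have holes. For $k\le N$, let
$y^k_1>\dots>y^k_{\lfloor k/2\rfloor}$ be the columns of $R$ in which the edge from row $k$ to row
$k+1$ is occupied.

\begin{theorem}\label{th_main}
Consider any sequence of domains with a wall such that $N\to\infty$. The following are equivalent.
\begin{enumerate}[(i)]
\item $N\,y^2_1/y^N_1\to\infty$ in probability.
\item There are deterministic $\sigma_N>0$ such that $y^k_i/\sigma_N$ converges to $g$.
\end{enumerate}
\end{theorem}

Note that $\lfloor N/2\rfloor\le y^N_1\le L$. So when $L=O(N)$, condition (i) only asks that the first
particle $y^2_1$ tend to infinity. For square ice this is automatic.

\begin{theorem}\label{th_ice}
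Let $u=v=1$. For every sequence of domains with a wall such that $N\to\infty$ and $L=o(N^{3/2})$,
statement (ii) holds, and $\liminf \sigma_N/\sqrt N\ge\sqrt{3/8}$. The condition $L=o(N^{3/2})$
cannot be weakened.
\end{theorem}

\noindent{\bf Remark.} Theorem \ref{th_ice} covers, for instance, ASMs that are symmetric in both
the vertical and the horizontal axis. Their central row is frozen, so a quarter of the matrix is a
rectangle with a wall.

\medskip

The process $g$ is known to arise from lozenge tilings of a half--hexagon \cite{FN} and from random sorting
networks \cite{GX}. Both results use determinantal formulas. Without a wall, the GUE--corners process was
predicted to be universal in \cite{OR}. This was proved for lozenge tilings of general domains in \cite{AG},
and the same limit was obtained for particular boundary conditions of the six--vertex model in \cite{G},
\cite{DR}, \cite{GL}. The recent works \cite{L}, \cite{BO} treat the Airy edge and the limit shape of
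ordinary ASMs. To our knowledge the corresponding universality problem at a wall was open, even for tilings,
and $g$ had not been obtained in any model of square ice.

We follow the scheme of \cite{G}. The Gibbs property reduces tightness of the whole array to tightness of
its first particle, and it realizes every limit point as the corners of a conjugation--invariant random
matrix. In \cite{G} that matrix is recognized from its diagonal, whose law comes from an exact formula.
A general domain has no such formula, and we use two soft arguments instead. The first shows that the matrix
has no outlying eigenvalues, which makes it Gaussian with a possibly random variance. The second shows that
the variance is not random. Theorem \ref{th_main} needs no enumeration at all. The other two theorems use
one, conjectured by Fischer \cite{F}.

\begin{theorem}[Fischer--Saikia \cite{FS}]\label{th_FS}
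For $1\le i\le n$, the number of VSASMs of size $2n+1$ whose second row has its leftmost $1$ in the $i$th column
equals a constant depending only on $n$ times
$$\frac{(2n+i-2)!\,(4n-i-1)!}{(i-1)!\,(2n-i)!}.$$
\end{theorem}

We expect (i) to hold for all the above weights when $L=O(N)$, but we prove this only for $u=v=1$.
We also expect $\sigma_N$ to be of order $\sqrt N$ in that regime. For a general domain of square ice we prove only the lower
bound.

Section \ref{s_Gibbs} collects the properties of discrete and continuous Gibbs measures.
Section \ref{s_tight} establishes tightness, and Section \ref{s_out} rules out outliers.
The three theorems are deduced in Section \ref{s_proof}.

\section{Gibbs measures on half patterns}\label{s_Gibbs}

\subsection{Discrete half patterns}

A \emph{half pattern} of depth $N$ is an array of positive integers $y^k_i$, $2\le k\le N$,
$1\le i\le\lfloor k/2\rfloor$, such that
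$$y^k_i>y^k_{i+1},\qquad y^{k+1}_i\ge y^k_i,\qquad y^k_i\ge y^{k+1}_{i+1}$$
whenever both sides are defined. These are the halved monotone triangles of \cite{F}.
We call $(y^k_i)_{k\ge 2i}$ the \emph{$i$th path} and write $\xi=y^2_1$.

Put $U(d)=V(d)=0$ for $d<0$, $U(0)=u$, $V(0)=v$, and $U(d)=V(d)=1$ for $d>0$. Both functions are
nondecreasing and log-concave on $\Z$. Let $\P^K_\lambda$ be the probability measure on half patterns
of depth $K$ with top row $y^K=\lambda$ that is proportional to
\begin{equation}\label{eq_Gibbs}
\prod V(y^{k+1}_i-y^k_i)\,\prod U(y^k_i-y^{k+1}_{i+1})\,\prod\one[y^k_i>y^k_{i+1}]\,\prod\one[y^k_i\ge1].
\end{equation}
It is defined for every strictly decreasing positive $\lambda$, since constant paths have positive weight.

\begin{lemma}\label{l_bij}
(a) In a domain with a wall, for $K\le N$, the conditional law of $y^2,\dots,y^K$ given
$y^K,\dots,y^N$ is $\P^K_{y^K}$.

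(b) VSASMs of size $2n+1$ are in bijection with half patterns of depth $2n+1$ with top row
$(n,\dots,1)$. If the columns are numbered from $-n$ to $n$, then $y^k$ lists the positive columns in which the
first $k$ rows sum to $1$.
\end{lemma}
\begin{proof}
A configuration in $R$ is determined by its vertical edges, and the rule at the vertices amounts to the
inequalities above. The vertex $(x,k+1)$ has four occupied edges if and only if $x=y^k_i=y^{k+1}_{i+1}$ for some $i$.
It has just its vertical edges occupied if and only if $x=y^k_i=y^{k+1}_i$ for some $i$. This gives (a).
For (b), restrict the usual bijection between ASMs and monotone triangles to symmetric ones, and note that a symmetric
set of $k$ integers contains $0$ exactly when $k$ is odd.
\end{proof}

\subsection{Correlation inequalities}

Call a function $w$ on $\Z^d$ a \emph{concave weight} if it is a product of factors $f(x_a)$ and
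$f(x_a-x_b)$, where each $f\ge0$ is log-concave and is supported on an interval. An example is \eqref{eq_Gibbs}.
Below, $\wedge$ and $\vee$ denote the coordinatewise minimum and maximum, and adding an integer to a vector adds
it to every coordinate. The next lemma is standard for random surfaces, cf.\ \cite{S}.

\begin{lemma}\label{l_AD}
Let $w$ be a concave weight. All measures below are assumed to have finite nonempty support.
\begin{enumerate}[(a)]
\item If $\P$ is proportional to $w$, then for all sets $A,B$ and integers $r\ge0$,
$$\P(A)\P(B)\le\P\big(A\wedge(B+r)\big)\,\P\big((A-r)\vee B\big).$$
\item Under $\P$, each coordinate has a log-concave law supported on an interval.
\item Split the coordinates as $(x,\eta)$. If $\eta\le\eta'$ and $F\ge0$ is nondecreasing, then the law
proportional to $w(\cdot,\eta')F$ stochastically dominates the law proportional to $w(\cdot,\eta)$.
\end{enumerate}
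\end{lemma}
\begin{proof}
The four functions theorem \cite{AD} says that if $f_1,\dots,f_4\ge0$ satisfy
$f_1(x)f_2(x')\le f_3(x\wedge x')f_4(x\vee x')$ for all $x,x'$, then
$\sum f_1\sum f_2\le\sum f_3\sum f_4$.

Put $X=x\wedge(x'+r)$ and $X'=(x-r)\vee x'$. Then $X+X'=x+x'$. Moreover, $X_a$ lies between $x_a$ and $x'_a$,
and $X_a-X_b$ lies between $x_a-x_b$ and $x'_a-x'_b$. Log-concavity of each factor therefore gives
$w(x)w(x')\le w(X)w(X')$.

For (a), take $f_1=w\one_A$, $f_2=(w\one_B)(\cdot-r)$, $f_3=w\one_{A\wedge(B+r)}$ and
$f_4=(w\one_{(A-r)\vee B})(\cdot-r)$. For (b), apply (a) with $r=1$ to $A=\{x_a=p\}$ and $B=\{x_a=q\}$, $p\ge q+2$.
This yields $\P(x_a=p)\P(x_a=q)\le\P(x_a=q+1)\P(x_a=p-1)$.
For (c), let $E$ be an increasing event, and use the case $r=0$ with $f_1=w(\cdot,\eta)\one_E$,
$f_2=w(\cdot,\eta')F$, $f_3=w(\cdot,\eta)$ and $f_4=w(\cdot,\eta')F\one_E$.
\end{proof}

If $X$ has a log-concave law on an interval of $\Z_{\ge0}$, then its tail function is log-concave too.
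Markov's inequality then shows that, when $\E X\ge1$,
\begin{equation}\label{eq_tail}
\P(X\ge 3r\,\E X)\le2^{-r},\qquad r=1,2,\dots.
\end{equation}

The next inequality is the tool that will make the variance of the limit deterministic.

\begin{lemma}\label{l_shift}
In any domain with a wall, for $4\le k\le N$ and $s,t>0$,
$$\P(y^k_1\ge t)\,\P(y^k_1\le s)\le\P(y^k_1\ge t,\ y^k_2\le s).$$
In particular, this holds under $\P^N_\lambda$.
\end{lemma}
\begin{proof}
Fix a configuration $\omega_0$. Encode any configuration $\omega$ by a function $\phi$ on the faces of
$\Z^2$, as follows. It vanishes on the face centered at $(L+\frac12,\frac12)$, and it increases by
$\omega(e)-\omega_0(e)$ when an edge $e$ is crossed leftwards or upwards. This is consistent, because
$\omega-\omega_0$ is a divergence--free flow on $\Z^2$. The function $\phi$ is constant outside a fixed box,
so it has finitely many coordinates.

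The conditions $\omega(e)\in\{0,1\}$ and the boundary condition confine differences of $\phi$ to
intervals. Now consider the four faces around a vertex of $\Omega$. Up to a constant,
$\phi_{NW}-\phi_{SE}$ equals $\omega(\text{bottom})+\omega(\text{left})\in\{0,1,2\}$, and these three values
carry the factors $1,1,u$ in \eqref{eq_weight}. Up to a constant, $\phi_{SW}-\phi_{NE}$ equals
$\omega(\text{bottom})-\omega(\text{right})\in\{-1,0,1\}$, and these values carry the factors $1,1,v$.
Hence the law of $\phi$ is given by a concave weight.

On the face centered at $(x+\frac12,k+\frac12)$, $0\le x\le L$, the function $\phi$ differs by a deterministic
number from $h(x)=\#\{i:y^k_i>x\}$. Apply Lemma \ref{l_AD}(a) with $r=1$, $A=\{y^k_1\ge t\}$ and $B=\{y^k_1\le s\}$.
If $h$ comes from $A$ and $h'$ from $B$, then $\min(h,h'+1)$ is at least $1$ at $\lceil t\rceil-1$ and at most $1$ at
$\lfloor s\rfloor$. So every configuration in $A\wedge(B+1)$ has $y^k_1\ge t$ and $y^k_2\le s$.
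\end{proof}

\subsection{Continuous Gibbs property}

Let $m=\lfloor K/2\rfloor$ and $x_1\ge\dots\ge x_m\ge0$. Let $B(x)$ be the $K\times K$ block--diagonal matrix with
blocks $\left(\begin{smallmatrix}0&x_i\\-x_i&0\end{smallmatrix}\right)$, followed by a zero if $K$ is odd.
Let $O$ be a Haar--distributed orthogonal matrix. The corners of $O^TB(x)O$ define an array $z^2,\dots,z^K$,
in the same way as the corners of $G$ define $g$. Denote its law by $\Pi^K_x$. It is weakly continuous in $x$.

We use two known facts. First, if $x_1>\dots>x_m>0$, then $\Pi^K_x$ is the uniform measure on the polytope
\begin{equation}\label{eq_polytope}
z^K=x,\qquad z^{k+1}_i\ge z^k_i,\qquad z^k_i\ge z^{k+1}_{i+1},\qquad z^k_i\ge0,
\end{equation}
see \cite{D}. Second, $\sqrt{-1}\,G$ is a Wigner matrix, so the semicircle law and the convergence of the largest eigenvalue
\cite[Chapters 2 and 5]{BS} give
\begin{equation}\label{eq_edge}
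\frac{g^k_1}{2\sqrt k}\to1,\qquad\frac{g^k_2}{2\sqrt k}\to1\qquad\text{in probability as }k\to\infty.
\end{equation}

\begin{definition}
An infinite random array $z=(z^k_i)$ is \emph{Gibbs} if, for every $K$, the conditional law of
$z^2,\dots,z^K$ given $z^K$ is $\Pi^K_{z^K}$.
\end{definition}

Part (b) below is the Gaussian case of the classification of invariant infinite matrices in
\cite{P}, \cite{OV}. We include a direct proof.

\begin{proposition}\label{p_char}
Let $z$ be a Gibbs array with $\E(z^2_1)^2=1$.
\begin{enumerate}[(a)]
\item For all $K\ge 2j$ and $\eps>0$, we have $\P(z^K_j\ge\eps K)\le1/(2j\eps^2)$.
\item If $z^K_1/K\to0$ in probability, then $z$ has the law of $\sqrt\gamma\,g$, where $\gamma\ge0$ is independent
of $g$ and $\E\gamma=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $M=O^TB(z^K)O$, with $O$ independent of $z$. The corners of $M$ have the law of $z^2,\dots,z^K$.
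All off--diagonal entries of $M$ have the same second moment, and $|M_{12}|$ has the law of $z^2_1$. Hence
$$\E\sum_i(z^K_i)^2=\E\sum_{a<b}M_{ab}^2=\binom K2,$$
and (a) follows from Markov's inequality.

For (b), the variables $\gamma_K=2K^{-2}\sum_i(z^K_i)^2$ have mean at most $1$. So they converge in law to some
$\gamma$ along a subsequence. Fix $k$, let $X$ be a $K\times k$ matrix of independent standard Gaussians,
and put $S=X^TX/K$. The first $k$ columns of $O$ have the law of $X(X^TX)^{-1/2}$. Thus the $k\times k$
corner of $M$ has the law of
$$S^{-1/2}\Big(\sum_i\frac{z^K_i}{K}\,W_i\Big)S^{-1/2},\qquad
(W_i)_{ab}=X_{2i-1,a}X_{2i,b}-X_{2i,a}X_{2i-1,b}.$$
Here $S$ tends to the identity matrix. The $W_i$ are i.i.d., and their entries above the diagonal are centered,
uncorrelated and of variance $2$. Since $z^K_1/K\to0$, Lindeberg's theorem, applied conditionally on $z^K$,
shows that the corner converges in law to $\sqrt\gamma$ times an independent copy of the corner of $G$.
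The law of $z^2,\dots,z^k$ does not depend on $K$, so $z$ has the law of $\sqrt\gamma\,g$.
Finally, $\E\gamma=\E(z^2_1)^2=1$.
\end{proof}

\section{Tightness}\label{s_tight}

In this section and the next, $y$ has law $\P^N_\lambda$ for a deterministic sequence of top rows $\lambda$.
We set $\sigma(\lambda)=(\E^N_\lambda\,\xi^2)^{1/2}$ and abbreviate it to $\sigma$.

\begin{proposition}\label{p_tight}
Suppose that $N\to\infty$ and $\sigma\to\infty$. Then every entry of $y/\sigma$ is tight, and every
subsequential limit $z$ is a Gibbs array with $\E(z^2_1)^2=1$.
\end{proposition}

We need two lemmas. The first is the counterpart of the tightness lemma of \cite{G}.

\begin{lemma}\label{l_first}
For every $k\ge 2$ and every top row $\mu$, we have $\P^k_\mu(\xi>\mu_1/2)\ge(v/2)^k$.
\end{lemma}

\begin{lemma}\label{l_kernel}
Fix $K$. If $\sigma\to\infty$ and $\mu/\sigma\to x$, then the law of $y/\sigma$ under $\P^K_\mu$ converges to
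$\Pi^K_x$. The coordinates of $x$ are allowed to coincide or to vanish.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p_tight}]
By Lemma \ref{l_AD}(b), $\xi$ is log-concave. Since $1\le\E\xi\le\sigma$, the bound \eqref{eq_tail} shows that
$\xi^2/\sigma^2$ is uniformly integrable. Lemma \ref{l_first}, applied conditionally on row $k$, gives
$$\P(y^k_1>2r\sigma)\le(2/v)^k\,\P(\xi>r\sigma).$$
As $y^k_1$ is the largest entry of its row, all entries are tight. Uniform integrability gives $\E(z^2_1)^2=1$.
Given $y^K$, the first $K$ rows have law $\P^K_{y^K}$. Lemma \ref{l_kernel} and the extended continuous mapping theorem
carry this property over to the limit.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l_first}]
Condition on all paths but the first. The factors of \eqref{eq_Gibbs} that link it to the second path are
nondecreasing in the first path, so by Lemma \ref{l_AD}(c) deleting them can only lower it.
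What remains is a measure on sequences $1\le y^2_1\le\dots\le y^k_1=\mu_1$ with weights between $v^k$ and $1$.
The fraction of these sequences that have $y^2_1>\mu_1/2$ is
$$\prod_{i=0}^{k-3}\frac{\lceil\mu_1/2\rceil+i}{\mu_1+i}\ge2^{-k}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{l_kernel}]
If $x_1>\dots>x_m>0$, the polytope \eqref{eq_polytope} has nonempty interior. The weight \eqref{eq_Gibbs} equals $1$ at
lattice points where no inequality is an equality, and it is at most $1$ at the others, which are a vanishing fraction.
So the claim is the convergence of Riemann sums.

In general, fix $\eps>0$ and put $\mu^+_i=\mu_i+(m+1-i)\lceil\eps\sigma\rceil$ and $\delta=m\lceil\eps\sigma\rceil$.
Let $y$ and $y^+$ have laws $\P^K_\mu$ and $\P^K_{\mu^+}$. By Lemma \ref{l_AD}(c) we can couple them so that
$y\le y^+$. On the other hand, the law of $y+\delta$ is obtained from that of $y^+$ by raising the top row to $\mu+\delta$ and
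requiring all entries to be at least $1+\delta$. Hence $y+\delta$ dominates $y^+$, and in our coupling
$\E|(y^+)^k_i-y^k_i|\le\delta$ for every entry. The first case applies to $y^+$. It remains to let $\eps\to0$ and use the continuity of $\Pi^K_x$.
\end{proof}

\section{Absence of outliers}\label{s_out}

\begin{proposition}\label{p_out}
In the setting of Proposition \ref{p_tight}, suppose also that $\lambda_1/(N\sigma)\to0$. Then every
subsequential limit $z$ satisfies $z^k_1/k\to0$ in probability as $k\to\infty$.
\end{proposition}

The hypothesis concerns row $N$, while the conclusion concerns rows that stay fixed as $N\to\infty$.
The following lemma connects the two. Its constant does not depend on the length of the interval.
The use of monotone resampling is borrowed from \cite{CH}, and from \cite{A} in the case of square ice.

\begin{lemma}\label{l_bridge}
For $j\ge1$ and $\delta>0$ there is a constant $A$ with the following property. Let $2j\le k_0<k_1\le N$, let $b\in\Z$, let
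$s$ be a positive multiple of $2j$, and put $\ell(k)=b+s(k-k_0)$. Condition on all entries except the $y^k_i$ with $i\le j$ and
$k_0<k<k_1$.
\begin{enumerate}[(a)]
\item If $y^{k_0}_j\ge\ell(k_0)$ and $y^{k_1}_j\ge\ell(k_1)$, then with probability at least $1-\delta$,
$$y^k_j\ge b+\tfrac14 s(k-k_0)-As\qquad\text{for all }k\in[k_0,k_1].$$
\item If $k_0\ge2j+2$, $y^{k_0}_1\le\ell(k_0)$, $y^{k_1}_1\le\ell(k_1)$, and $y^k_{j+1}\le\ell(k)$ on $[k_0,k_1]$, then
with probability at least $1-\delta$,
$$y^k_1\le b+2s(k-k_0)+As\qquad\text{for all }k\in[k_0,k_1].$$
\end{enumerate}
\end{lemma}

We derive the proposition first and prove the lemma afterwards.

\begin{proof}[Proof of Proposition \ref{p_out}]
Pass to a subsequence along which $y/\sigma$ converges to $z$. Fix $\eps>0$, and then fix $j$ with
$25/((j+1)\eps^2)<\eps$. Let $s$ be a multiple of $2j(j+1)$ with $s/\sigma\to\eps$, and put $k_0=2j+2$.

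We first show that path $j+1$ stays below a line of slope $s$. Let $A$ be the constant of Lemma \ref{l_bridge} for $j+1$ paths and $\delta=1/2$.
Fix $K>k_0$ so large that $(K-k_0)/4-A\ge K/5$. Let $\tau$ be the largest $k\in(K,N]$ such that
$y^k_{j+1}\ge s(k-k_0)$, if there is one. The event $\{\tau=k\}$ is determined by the rows $k,\dots,N$.
On this event, Lemma \ref{l_bridge}(a) applies on $[k_0,k]$ with $b=0$, and it gives $y^K_{j+1}\ge sK/5$ with conditional probability at
least $1/2$. Summing over $k$ and using Proposition \ref{p_char}(a), we get
$$\limsup_{N\to\infty}\P(\tau\text{ exists})\le2\,\P\big(z^K_{j+1}\ge\eps K/5\big)\le\frac{25}{(j+1)\eps^2}<\eps.$$

Next, by tightness, choose $r$ such that $\P(y^K_1>r\sigma)<\eps$ for all large $N$. Put $b=\lceil r\sigma\rceil+sK$ and
$\ell(k)=b+s(k-K)$, so that $\ell(k)\ge sk$. For large $N$ we have $y^N_1=\lambda_1\le sN\le\ell(N)$. Moreover, with
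probability at least $1-2\eps$, we have $y^K_1\le\ell(K)$ and $y^k_{j+1}\le\ell(k)$ for all $k\in[K,N]$.
Apply Lemma \ref{l_bridge}(b) on $[K,N]$ with $\delta=\eps$, and let $N\to\infty$. We obtain a constant $C$, independent of $k$, such that
$$\P(z^k_1>C+2\eps k)\le3\eps\qquad\text{for all }k\ge K.$$
Since $\eps$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l_bridge}]
Put $I=\{1,\dots,j\}$ in case (a) and $I=\{-j,\dots,-1\}$ in case (b). For a positive integer $r_0$, to be chosen below, set
$$s_i=s\Big(1-\frac i{2j}\Big)\in\Big[\frac s2,\frac{3s}2\Big],\qquad \ell_i(k)=b-8ir_0s+s_i(k-k_0),\qquad |i|\le j.$$
These lines take integer values, and $\ell_0=\ell$. Let $q_i$, $i\in I$, be independent paths on $[k_0,k_1]$ with weights
$\prod_kV(q_i(k+1)-q_i(k))$, such that $q_i=\ell_i$ at both endpoints. Let $E$ be the event that
$$|q_i(k)-\ell_i(k)|\le\frac{s(k-k_0)}{5j}+2r_0s\qquad\text{for all }i\in I,\ k\in[k_0,k_1].$$

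We claim that $\P(E)\ge1-\delta$ when $r_0=r_0(j,\delta)$ is large. The increments of $q_i$ are nonnegative and exchangeable,
with mean $s_i\ge1$. They are log-concave by Lemma \ref{l_AD}(b), so by \eqref{eq_tail} their variance is at most $Cs^2$
for an absolute constant $C$. Their covariances are nonpositive, because their sum is fixed. Let $S_r$ be the sum of the
first $r$ increments. Then $S_r/r$ is a reverse martingale, and if $r_0\le k_1-k_0$, Doob's inequality gives
$$\P\Big(\max_{r\ge r_0}\Big|\frac{S_r}r-s_i\Big|>\frac s{5j}\Big)\le\frac{25\,Cj^2}{r_0}.$$
Outside this event, $0\le S_r\le S_{r_0}\le2r_0s$ for $r\le r_0$, and hence $|S_r-s_ir|\le2r_0s$ for such $r$.
If $r_0>k_1-k_0$, this last bound holds deterministically for all $r$. A union bound over $i\in I$ proves the claim.

In case (b), also set $q_0=\ell$. On $E$, for consecutive indices and $k_0\le k<k_1$,
\begin{equation}\label{eq_sep}
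q_i(k)-q_{i+1}(k+1)\ge8r_0s+\frac{s(k-k_0)}{2j}-\frac{3s}2-\frac{s\,(2(k-k_0)+1)}{5j}-4r_0s>0.
\end{equation}

Now compare the conditional law in the lemma with a modified one, using Lemma \ref{l_AD}(c).
In case (a), delete the factors $\one[y^k_i\ge1]$ and those linking path $j$ to path $j+1$, and lower the endpoints of
paths $1,\dots,j$ to those of $\ell_1,\dots,\ell_j$. This lowers the paths stochastically.
In case (b), keep all factors, and raise the endpoints of paths $1,\dots,j$ to those of $\ell_{-j},\dots,\ell_{-1}$.
This raises the paths stochastically.

In both cases the modified law is the law of $(q_i)_{i\in I}$, reweighted by a factor with values in $[0,1]$.
By \eqref{eq_sep} this factor equals $1$ on $E$; in case (b) we use here that $1\le y^k_{j+1}\le q_0(k)$.
So $E$ has probability at least $1-\delta$ under the modified law as well. On $E$, the path $q_j$ obeys the bound in (a) and the
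path $q_{-j}$ obeys the bound in (b), with $A=8(j+1)r_0$.
\end{proof}

\section{Proofs of Theorems \ref{th_VSASM}--\ref{th_ice}}\label{s_proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
\emph{Step 1: a deterministic top row.} Suppose that $y$ has law $\P^N_\lambda$, where $N\to\infty$ and
$N\sigma(\lambda)/\lambda_1\to\infty$. We claim that $y/\sigma(\lambda)$ converges to $g$.

Since $\lambda_1\ge\lfloor N/2\rfloor$, we have $\sigma(\lambda)\to\infty$. By Propositions \ref{p_tight}, \ref{p_out} and
\ref{p_char}(b), every subsequential limit has the form $z=\sqrt\gamma\,g$ with $\E\gamma=1$.
Passing to the limit in Lemma \ref{l_shift} gives
$$\P(z^k_1>t)\,\P(z^k_1<s)\le\P(z^k_1\ge t,\ z^k_2\le s).$$
Take $s=2\alpha\sqrt k$ and $t=2\beta\sqrt k$ with $0<\alpha<\beta$, and let $k\to\infty$. By \eqref{eq_edge},
$$\P(\sqrt\gamma>\beta)\,\P(\sqrt\gamma<\alpha)\le\P(\sqrt\gamma\ge\beta,\ \sqrt\gamma\le\alpha)=0.$$
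So $\gamma$ is deterministic, and therefore equal to $1$. This proves the claim.

\emph{Step 2: (i) implies (ii).} Now $y^N$ is random. Put $S=\sigma(y^N)$. By Lemma \ref{l_bij}(a) and Chebyshev's
inequality, $\P(\xi>rS)\le r^{-2}$. Hence (i) implies that $NS/y^N_1\to\infty$ in probability.
Choose sets of top rows, of probability tending to $1$, on which $N\sigma(\lambda)/\lambda_1$ tends to infinity
uniformly. Step 1 applies to every sequence drawn from these sets, so $y/S$ converges to $g$.

Let $\sigma_N$ be a median of $S$. It remains to show that $S/\sigma_N\to1$ in probability.
Fix $\delta,\eps\in(0,1/4)$ and put $\rho=(1+\delta)/(1-\delta)$. By \eqref{eq_edge} there is $k$ such that, for large $N$, the event
$$E=\Big\{1-\delta<\frac{y^k_2}{2\sqrt k\,S}<\frac{y^k_1}{2\sqrt k\,S}<1+\delta\Big\}$$
has probability at least $1-\eps$. For $x>0$, take $s=2\sqrt k\,(1+\delta)x$ and $t=\rho s$.
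On $E$, the inequality $S\le x$ implies $y^k_1\le s$, and $S\ge\rho^2x$ implies $y^k_1\ge t$.
Also $y^k_1<\rho\,y^k_2$ on $E$, so the event $\{y^k_1\ge t,\ y^k_2\le s\}$ is disjoint from $E$. Lemma \ref{l_shift} now yields
$$\big(\P(S\le x)-\eps\big)_+\,\big(\P(S\ge\rho^2x)-\eps\big)_+\le\eps.$$
Taking $x=\sigma_N$ and $x=\sigma_N/\rho^2$, we find that $\P(S\ge\rho^2\sigma_N)$ and $\P(S\le\rho^{-2}\sigma_N)$ are both at most $5\eps$.
As $\delta$ and $\eps$ are arbitrary, (ii) follows.

\emph{Step 3: (ii) implies (i).} The variable $\xi$ is a positive integer and $\xi/\sigma_N$ converges to $|N(0,1)|$, so
$\sigma_N\to\infty$. Fix $\eps>0$ and take even integers $s$ with $s/\sigma_N\to\eps$. On the event $\{y^N_1\ge sN\}$, apply
Lemma \ref{l_bridge}(a) on $[2,N]$ with $j=1$, $b=0$ and $\delta=1/2$. For every fixed $k$ this gives
$$\limsup_{N\to\infty}\P(y^N_1\ge sN)\le2\,\P\Big(g^k_1\ge\eps\big(\tfrac{k-2}4-A\big)\Big).$$
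By \eqref{eq_edge}, the right side tends to $0$ as $k\to\infty$. Thus $y^N_1/(N\sigma_N)\to0$ in probability.
Since $\xi/\sigma_N$ has an almost surely positive limit, (i) follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th_VSASM} and \ref{th_ice}]
Let $\xi_n$ denote the entry $y^2_1$ for a uniformly random VSASM of size $2n+1$. The leftmost $1$ of the second row is in
the column with index $i=n+1-\xi_n$, counted from the left. By Theorem \ref{th_FS}, for $1\le x<n$,
$$\frac{\P(\xi_n=x+1)}{\P(\xi_n=x)}=\frac{(3n+x-1)(n-x)}{(3n-x-1)(n+x)}=\frac{1-t}{1+t},\qquad
t=\frac{x(2n-1)}{n(3n-1)-x^2}.$$
This ratio is always at most $e^{-x/n}$, and for $x=O(\sqrt n)$ its logarithm is $-\frac{4x}{3n}+O(n^{-3/2})$.
Multiplying the ratios, we conclude that
\begin{equation}\label{eq_half}
\xi_n\big/\sqrt{3n/4}\ \text{ converges in law to }\ |N(0,1)|.
\end{equation}

Consider any domain with a wall, let $u=v=1$, and put $n=\lfloor(N-1)/2\rfloor$. The row $y^{2n+1}$ consists of $n$ distinct
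positive integers, so it is at least $(n,\dots,1)$. By Lemmas \ref{l_bij} and \ref{l_AD}(c), $\xi$ stochastically dominates $\xi_n$.
If $L=o(N^{3/2})$, then \eqref{eq_half} shows that $N\xi/y^N_1\ge N\xi/L\to\infty$ in probability.
Theorem \ref{th_main} gives (ii), and the same domination gives $\liminf\sigma_N/\sqrt N\ge\sqrt{3/8}$.

To see that the condition on $L$ is sharp, take the rectangle with $N=2n+1$ and the fixed top row $(L,n-1,\dots,1)$, $L\ge n$.
Suppose that (ii) holds. Deleting the factors that link the second path to the first can only raise the paths
$2,\dots,n$, and after a shift by two rows they become the half pattern of a uniform VSASM of size $2n-1$.
So $y^4_2$ is dominated by $\xi_{n-1}$. As $g^4_2>0$, this forces $\sigma_N=O(\sqrt N)$, and then (i) forces $L=o(N^{3/2})$.
This completes the proof of Theorem \ref{th_ice}.

A VSASM is the case $L=n$, $N=2n+1$. Comparing (ii) with \eqref{eq_half} gives $\sigma_N\sim\sqrt{3N/8}$.
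The entries of $g$ are almost surely distinct. So, with probability tending to $1$, the rows $y^{k-1}$ and $y^k$ have no common entry.
On this event the $1$s in row $k$ of the matrix occupy exactly the columns $\pm y^k_i$, together with the central column when $k$
is odd. There are $k$ of them, and $\eta^k_i=y^k_i$. Theorem \ref{th_VSASM} follows.
\end{proof}

\end{document}
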